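\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\renewcommand*{\thesubsection}{\thesection\alph{subsection}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\bx}{\mathcal B(X)}
\newcommand{\pss}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Brown--Chevreau--Pearcy Theorem on Banach spaces]{The Brown--Chevreau--Pearcy Theorem on arbitrary Banach spaces}
\author{Claude}
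\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on any complex Banach space, a polynomially bounded operator whose spectrum contains the unit circle has a non-trivial invariant subspace. This settles the problem left open by Ambrozie and M\"uller, who obtained the conclusion for the adjoint, and hence for reflexive spaces. We show in fact that such an operator either has a non-trivial hyperinvariant subspace or is reflexive. The method also extends Stampfli's theorem on $M$-spectral sets to all Banach spaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the existence of invariant subspaces for Banach space operators with a \emph{large spectrum}, when nothing is assumed about the geometry of the space.

\medskip
We let $X$ be an arbitrary complex Banach space of dimension at least $2$, and $\bx$ the algebra of its bounded operators. Subspaces are closed, and a subspace is \emph{non-trivial} if it differs from $\{0\}$ and $X$. A subspace is \emph{hyperinvariant} for $T\in\bx$ if it is invariant under all operators commuting with $T$. The operator $T$ is \emph{reflexive} if each $S\in\bx$ that preserves all the invariant subspaces of $T$ lies in the closure of the polynomials in $T$ for the Weak Operator Topology.

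\medskip
Our starting point is the article \cite{GM} of Grivaux and Matheron, a sequel to \cite{GMM}. In the sense of Baire category, most contractions on $\ell_p$, $1<p<\infty$, have the closed unit disk as their spectrum, and one would like to turn this information into an invariant subspace. It is proved in \cite{GM} that the thick spectrum theorems of Eschmeier and Prunaru \cite{EP1,EP2} do not apply to these operators: Properties $(\beta)$ and $(\delta)$ fail, and the localizable spectrum is empty. The criterion that does apply, when $p=2$, is the theorem of Brown, Chevreau and Pearcy \cite{BCP}: a Hilbert space contraction whose spectrum contains the unit circle has a non-trivial invariant subspace.

\medskip
The theorems of Eschmeier and Prunaru hold on every Banach space. We show that the same is true of the Brown--Chevreau--Pearcy Theorem, once ``contraction'' is replaced by what von Neumann's inequality provides, namely polynomial boundedness. For reflexive spaces, this is a theorem of Ambrozie and M\"uller \cite{AM}. Our proof does not use \cite{AM} or \cite{BCP}, and it requires neither dilations nor Carleson interpolation.

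\medskip
We write $\D$ for the open unit disk, $\T$ for the unit circle, $m$ for normalized Lebesgue measure on $\T$, and $\sigma(T)$ for the spectrum of $T$.

\section{Background from the theory of dual algebras}\label{S2}

This section fixes the vocabulary and describes earlier work.

\subsection{Polynomially bounded operators}
An operator $T\in\bx$ is \emph{polynomially bounded}, with constant $M$, if $\|f(T)\|\le M\sup_\D|f|$ for every polynomial $f$. In that case $\sigma(T)\subseteq\overline\D$, we have $\|(z-T)^{-1}\|\le M/(|z|-1)$ for $|z|>1$, and the map $f\mapsto f(T)$ extends to the disk algebra $A(\D)$. Since the non-invertible operators form a closed set, $f(\sigma(T))\subseteq\sigma(f(T))$ for all $f\in A(\D)$.

\subsection{The predual of $H^\infty$}
Let $\Omega\neq\emptyset$ be a bounded open subset of $\C^d$. For $\lambda\in\Omega$, let $\delta_\lambda\in H^\infty(\Omega)^*$ be the evaluation at $\lambda$, and let $Q(\Omega)$ be the closed linear span of these functionals. It is classical that $Q(\Omega)^*=H^\infty(\Omega)$ isometrically. For the disk, $Q(\D)=L^1(\T)/H^1_0$ consists of the functionals $f\mapsto\int fk\,dm$ with $k\in L^1(\T)$. The algebra $H^\infty(\Omega)$ acts on $Q(\Omega)$ by $\pss{f\cdot h}{g}:=\pss{h}{fg}$, and $\|f\cdot h\|\le\|f\|_\infty\|h\|$.

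\subsection{Dominating sets}
A set $\Lambda\subseteq\Omega$ is \emph{dominating} if $\sup_\Lambda|f|=\|f\|_\infty$ for all $f\in H^\infty(\Omega)$. By the Hahn--Banach Theorem, the unit ball of $Q(\Omega)$ is then the closed absolutely convex hull of $\{\delta_\lambda;\ \lambda\in\Lambda\}$. By Fatou's Theorem, $\Lambda\subseteq\D$ is dominating as soon as almost every point of $\T$ is a non-tangential limit of points of $\Lambda$.

\subsection{Representations}\label{rep}
We call a unital subalgebra $A\subseteq H^\infty(\Omega)$ \emph{ample} if each $f\in H^\infty(\Omega)$ is the pointwise limit of a sequence $(f_n)\subseteq A$ with $\|f_n\|_\infty\le\|f\|_\infty$. The basic example is $A(\D)$. The norm of any $h\in Q(\Omega)$ can be computed on the unit ball of an ample algebra.

A \emph{representation} of $A$ with bound $M$ is a unital homomorphism $\pi:A\to\bx$ of norm at most $M$. It is \emph{absolutely continuous} if, for all $x\in X$ and $x^*\in X^*$, there is an element $x\otimes x^*$ of $Q(\Omega)$, necessarily unique, such that
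\[
\pss{x\otimes x^*}{f}=\pss{\pi(f)x}{x^*}\qquad\text{for all }f\in A.
\]
We then have $\|x\otimes x^*\|\le M\|x\|\,\|x^*\|$, and
\[
f\cdot(x\otimes x^*)=\pi(f)x\otimes x^*=x\otimes\pi(f)^*x^*\qquad\text{for all }f\in A.
\]

Set once and for all $\eta:=10^{-4}$. We say that $\pi$ has \emph{Property} (E) if there are a dominating sequence $(\lambda_j)\subseteq\Omega$ and unit vectors $u_j\in X$ such that
\begin{equation}\label{E}
\sum_j\|\pi(f)u_j-f(\lambda_j)u_j\|\le\eta\,\|f\|_\infty\qquad\text{for all }f\in A.
\end{equation}
For a polynomially bounded operator $T$, all these terms refer to the representation $f\mapsto f(T)$ of $A(\D)$.

\subsection{Invariant subspaces}
The technique of Scott Brown \cite{Br} produces invariant subspaces by solving the equation $x\otimes x^*=h$ through successive approximations. Replacing $(x,x^*)$ by $(x+u,x^*+u^*)$ creates the intended correction $u\otimes u^*$, but also two \emph{cross terms} $u\otimes x^*$ and $x\otimes u^*$. These may be much larger than the correction, and controlling them is the main difficulty. On Hilbert space, this was achieved with the help of dilation theory in \cite{BCP} and in the exact factorization theorems of Bercovici \cite{Be} and Chevreau \cite{Ch}. Brown and Chevreau \cite{BC} then proved the corresponding reflexivity theorem.

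On Banach spaces, a lemma of Zenger \cite{Ze} serves as a substitute for orthogonality; see \cite{Es,EP1}. Ambrozie and M\"uller \cite{AM} combined it with a theorem of Apostol \cite{Ap} and with Carleson interpolation. For a polynomially bounded $T$ with $\sigma(T)\supseteq\T$, they proved that $T^*$ has a non-trivial invariant subspace, and that $T$ itself has one if $X$ is reflexive or if $T^nx\to0$ for all $x\in X$. R\'ejasse \cite{Rej} developed their method into factorization and reflexivity theorems. However, an invariant subspace of $T^*$ may be $w^*$-dense, in which case it yields nothing for $T$. The problem for $T$ on a general Banach space remained open; it is the subject of \cite{Li}, where it is reduced to two other open statements.

\subsection{Results}
Our main theorem, Theorem \ref{main}, is stated in Section \ref{S3} together with several consequences. We show there that, in the absence of hyperinvariant subspaces, the operator is absolutely continuous and has Property (E). In Section \ref{S4}, we deduce exact factorization from these two properties, and then reflexivity. The new ingredient is Lemma \ref{step}, which handles the cross terms without any assumption on the space or on the orbits. Section \ref{S5} applies the same factorization theorem to other domains and to $M$-spectral sets. Section \ref{S6} discusses what is left open.

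\subsection{Two elementary facts}
The following observations will be needed more than once.

\begin{fact}\label{approx}
If $(f_n)$ is bounded in $H^\infty(\Omega)$ and $f_n\to f$ pointwise, then $\|f_n\cdot h-f\cdot h\|\to0$ for every $h\in Q(\Omega)$.
\end{fact}

\begin{proof}
This holds for $h=\delta_\lambda$, and hence for all $h$ by linearity and density.
\end{proof}

\begin{fact}\label{inv}
Let $\pi:A\to\bx$ be absolutely continuous. If $x\otimes x^*=\delta_\lambda$ for some $x$, $x^*$ and $\lambda\in\Omega$, then $\pi(A)$ has a non-trivial invariant subspace.
\end{fact}

\begin{proof}
The closure $Z$ of $\{\pi(f)x;\ f\in A,\ f(\lambda)=0\}$ is invariant and annihilated by $x^*$, whereas $\pss{x}{x^*}=1$. So $Z\ne X$. If $Z=\{0\}$, then the line $\C x$ is invariant.
\end{proof}

\section{Operators whose spectrum contains the unit circle}\label{S3}

Here is the main result of the paper.

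\begin{theorem}\label{main}
Let $X$ be any complex Banach space, and let $T\in\bx$ be polynomially bounded with constant $M$. If $\sigma(T)\supseteq\T$, then $T$ has a non-trivial invariant subspace. More precisely, either $T$ has a non-trivial hyperinvariant subspace, or the following three assertions hold.
\begin{enumerate}[\rm (i)]
\item $T$ is absolutely continuous.
\item For all $h\in Q(\D)$, $x\in X$ and $x^*\in X^*$, there are $y\in X$ and $y^*\in X^*$ with $y\otimes y^*=h$ and
\[
\max\bigl(\|y-x\|,\|y^*-x^*\|\bigr)\le 2\cdot10^4\,M\,\|h-x\otimes x^*\|^{1/2}.
\]
\item $T$ is reflexive.
\end{enumerate}
\end{theorem}

We first derive a few corollaries. The Invariant Subspace Problem has a negative answer on $\ell_1$ by Read \cite{Re}, and also on $\ell_2$ by \cite{Cl} (see \cite{Ta}). Kmita and Lizama \cite[Theorem D]{KL} have shown that every non-empty compact set $K\subsetneq\T$ is equal to $\sigma(T)\cap\T$ for some Hilbert space contraction $T$ with no non-trivial invariant subspace. Together with Theorem \ref{main}, this gives the following characterization.

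\begin{corollary}
Let $K\subseteq\T$ be compact and non-empty. There exist a Banach space $X$ and a polynomially bounded $T\in\bx$ with $\sigma(T)\cap\T=K$ and with no non-trivial invariant subspace if and only if $K\ne\T$.
\end{corollary}

Let $\sigma_x(T)$ be the local spectrum of $T$ at $x$. It is shown in \cite{GM} that a typical contraction on $\ell_2$ has maximal local spectra, and therefore no minimal non-zero invariant subspace. The latter implication now holds on every Banach space.

\begin{corollary}
Let $T\in\bx$ be polynomially bounded, with $\sigma_x(T)\supseteq\T$ for all $x\neq0$. Then each non-zero invariant subspace of $T$ strictly contains another one.
\end{corollary}

\begin{proof}
If $Z$ is invariant and $0\ne x\in Z$, then $\sigma(T_{|Z})\supseteq\sigma_x(T)\supseteq\T$. Apply Theorem \ref{main} to $T_{|Z}$.
\end{proof}

\begin{corollary}\label{jordan}
Let $K$ be the closure of a bounded Jordan domain, and let $T\in\bx$ satisfy $\|f(T)\|\le M\sup_K|f|$ for all polynomials $f$. If $\partial K\subseteq\sigma(T)$, then $T$ has a non-trivial invariant subspace.
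\end{corollary}

\begin{proof}
By the theorems of Carath\'eodory and Mergelyan, a Riemann map extends to a homeomorphism $\varphi:K\to\overline\D$, and both $\varphi$ and $\varphi^{-1}$ are uniform limits of polynomials. Hence $T':=\varphi(T)$ is well defined and polynomially bounded, and $\sigma(T')\supseteq\varphi(\partial K)=\T$. Since $T=\varphi^{-1}(T')$ is a norm limit of polynomials in $T'$, it preserves the invariant subspaces of $T'$.
\end{proof}

\begin{corollary}
Let $T$ be as in Theorem \ref{main}, with no non-trivial hyperinvariant subspace. Then the non-cyclic vectors of $T$ are dense in $X$, and the ordered set of all subsets of $\N$ embeds into the lattice of invariant subspaces of $T$.
\end{corollary}

\begin{proof}
Note that $T$ has dense range, so $T^*$ is one-to-one. Given $x\in X$, apply (ii) with $x^*=0$ and $h=\varepsilon\delta_0$. We get $y$ with $\|y-x\|=O(\sqrt\varepsilon)$ and $y^*\ne0$ with $y\otimes T^*y^*=0$. So $y$ is not cyclic.

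Next, let $\lambda_j:=1-2^{-j}$, and choose $x,x^*$ with $x\otimes x^*=\sum_j2^{-j}\delta_{\lambda_j}$. Let $g_j\in A(\D)$ be $1-z$ times the Blaschke product with zeros $\lambda_k$, $k\neq j$. Set $x_j:=g_j(T)x$ and $x_j^*:=g_j(T)^*x^*$. Then $x_j\otimes x_k^*=0$ for $j\ne k$, and $\pss{x_k}{x_k^*}\ne0$. Hence, for $I\subseteq\N$, the invariant subspace generated by $\{x_j;\ j\in I\}$ contains $x_k$ if and only if $k\in I$.
\end{proof}

\medskip
The proof of Theorem \ref{main} begins with two lemmas, which bring us to the setting of Section \ref{rep}.

\begin{lemma}\label{ac}
Let $T$ be polynomially bounded with $\sigma(T)\supseteq\T$. If $T$ has no non-trivial hyperinvariant subspace, then $T$ is absolutely continuous.
\end{lemma}

We use a classical peak function argument, in a form that needs no weak compactness.

\begin{fact}\label{peak}
Let $A$ be a uniform algebra on a compact metric space $K$, and let $\pi:A\to\bx$ be a bounded unital homomorphism. Let $p\in A$ satisfy $p=1$ on a set $F\subseteq K$ and $|p|<1$ on $K\setminus F$. Let $\mu$ be a measure on $K$ representing a functional $f\mapsto\pss{\pi(f)x}{x^*}$. If $I-\pi(p)$ has dense range, then $\mu(F)=0$.
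\end{fact}

\begin{proof}[Proof of Fact \ref{peak}]
For $\varepsilon>0$, we have $|p|<1$ on the compact set $\{|1-p|\ge\varepsilon\}$. So $p^n(1-p)\to0$ uniformly. The bounded sequence $(\pi(p)^n)$ therefore tends to $0$ pointwise on the range of $I-\pi(p)$, and hence on $X$. It follows that $\mu(F)=\lim\int p^n\,d\mu=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ac}]
Given $x$ and $x^*$, let $\mu$ be a measure on $\T$ representing $f\mapsto\pss{f(T)x}{x^*}$ on $A(\D)$. Let $F\subseteq\T$ be compact with $m(F)=0$. By a theorem of Fatou, some $p\in A(\D)$ satisfies $p=1$ on $F$ and $|p|<1$ on $\overline\D\setminus F$. Since $p(\T)\subseteq\sigma(p(T))$, we have $p(T)\neq I$. The closure of the range of $I-p(T)$ is then a non-zero hyperinvariant subspace, so it is $X$. By Fact \ref{peak}, $\mu(F)=0$. By regularity, $\mu\ll m$.
\end{proof}

The second lemma is essentially Apostol's theorem \cite{Ap}, in the form used in \cite{AM}. We include a proof.

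\begin{lemma}\label{apostol}
Let $T$ be polynomially bounded with $\sigma(T)\supseteq\T$. If $T$ has no non-trivial hyperinvariant subspace, then $T$ has Property \emph{(E)}.
\end{lemma}

\begin{proof}
Let $\theta:=\eta/(4M)$, and
\[
\Lambda:=\bigl\{\lambda\in\D;\ \|(T-\lambda)u\|<\theta(1-|\lambda|)^3\text{ for some unit vector }u\bigr\}.
\]
If $\lambda\in\D\setminus\Lambda$, the range of $T-\lambda$ is closed, non-zero and hyperinvariant. So $T-\lambda$ is invertible, and $\|(\lambda-T)^{-1}\|\le\theta^{-1}(1-|\lambda|)^{-3}$.

\smallskip
We claim that all but countably many points of $\T$ are radial limits of points of $\Lambda$. Suppose not. Then, for some $r\in(0,1)$, the set
\[
B:=\{\zeta\in\T;\ s\zeta\notin\Lambda\text{ for all }s\in[r,1)\}
\]
is uncountable, so it contains one of its accumulation points $\zeta_0$. Since $r\zeta_0\notin\sigma(T)$, there is an open arc $J\ni\zeta_0$ with $rJ\cap\sigma(T)=\emptyset$. Choose disjoint closed arcs $J_1,J_2\subseteq J$ whose endpoints $a_i\neq b_i$ lie in $B$. Let $\Gamma_i$ be the positively oriented boundary of $\{s\zeta;\ r\le s\le2,\ \zeta\in J_i\}$, and let $q_i(z):=(z-a_i)^3(z-b_i)^3$. By the resolvent estimates inside and outside $\D$, the function $q_i(z)(z-T)^{-1}$ is continuous and bounded on $\Gamma_i\setminus\{a_i,b_i\}$. So we may set
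\[
R_i:=\frac1{2\pi\mathrm i}\int_{\Gamma_i}q_i(z)(z-T)^{-1}\,dz.
\]
Each contour lies outside the other one, so the resolvent identity and Cauchy's Theorem give $R_1R_2=0$.

An interior point $\zeta$ of the arc $J_i$ belongs to $\partial\sigma(T)$, so there are unit vectors $v_n$ with $(T-\zeta)v_n\to0$. From
\[
(z-T)^{-1}v_n=(z-\zeta)^{-1}v_n+(z-\zeta)^{-1}(z-T)^{-1}(T-\zeta)v_n
\]
we get $R_iv_n-q_i(\zeta)v_n\to0$, and hence $R_i\ne0$. Thus $\ker R_1$ is a non-trivial hyperinvariant subspace. This contradiction proves the claim.

\smallskip
Now partition $\D$ into the boxes
\[
\bigl\{se^{2\pi\mathrm it};\ 2^{-n-1}<1-s\le2^{-n},\ k2^{-n}\le t<(k+1)2^{-n}\bigr\},
\]
where $n\ge0$ and $0\le k<2^n$. Pick one point of $\Lambda$ in each box that meets $\Lambda$, and enumerate these points as $(\lambda_j)$. Then $\sum_j(1-|\lambda_j|)^2\le\sum_n2^n4^{-n}=2$. The boxes meeting a given radius lie in a non-tangential region with vertex at the end of that radius. So the claim shows that $(\lambda_j)$ is dominating.

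Let $u_j$ be a unit vector witnessing that $\lambda_j\in\Lambda$. For $f\in A(\D)$, we can write $f-f(\lambda_j)=(z-\lambda_j)g_j$ with $g_j\in A(\D)$ and $\|g_j\|_\infty\le2\|f\|_\infty/(1-|\lambda_j|)$. Therefore
\[
\sum_j\|f(T)u_j-f(\lambda_j)u_j\|\le2M\theta\,\|f\|_\infty\sum_j(1-|\lambda_j|)^2\le\eta\,\|f\|_\infty.\qedhere
\]
\end{proof}

Granting the two propositions of the next section, we can conclude.

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $T$ has no non-trivial hyperinvariant subspace. Then (i) holds by Lemma \ref{ac}. Assertion (ii) follows from Lemma \ref{apostol} and Proposition \ref{facto}, and (iii) follows from Proposition \ref{refl}. Finally, (ii) with $h=\delta_0$ and Fact \ref{inv} give a non-trivial invariant subspace.
\end{proof}

\section{Factorization and reflexivity}\label{S4}

\subsection{Exact factorization}
We work with a general domain, since this costs nothing and will be useful in Section \ref{S5}.

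\begin{proposition}\label{facto}
Let $A\subseteq H^\infty(\Omega)$ be ample, and let $\pi:A\to\bx$ be an absolutely continuous representation with bound $M$ and with Property \emph{(E)}. For all $h\in Q(\Omega)$, $x\in X$ and $x^*\in X^*$, there are $y\in X$ and $y^*\in X^*$ with $y\otimes y^*=h$ and
\[
\max\bigl(\|y-x\|,\|y^*-x^*\|\bigr)\le\frac{2M}{\eta}\,\|h-x\otimes x^*\|^{1/2}.
\]
\end{proposition}

Two lemmas are needed. The first one is Zenger's Lemma \cite{Ze}, with its usual variational proof. We add a universal bound on the coefficients, which dispenses with any independence assumption on the vectors.

\begin{lemma}\label{zenger}
Let $u_1,\dots,u_n\in X$ be unit vectors, and let $\alpha_1,\dots,\alpha_n>0$ have sum $1$. There exist $v^*\in X^*$ and $w_1,\dots,w_n\in\C$ such that
\[
\|v^*\|\le1,\qquad\Bigl\|\sum_jw_ju_j\Bigr\|\le1,\qquad w_j\pss{u_j}{v^*}=\alpha_j,\qquad|w_j|\le e.
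\]
\end{lemma}

\begin{proof}
The function $\Phi(x^*):=\prod_j|\pss{u_j}{x^*}|^{\alpha_j}$ is $w^*$-continuous and not identically zero. Let $v^*$ maximize it on the unit ball of $X^*$, and set $w_j:=\alpha_j/\pss{u_j}{v^*}$. If $\|x^*\|\le1$, then the derivative of $t\mapsto\log\Phi(v^*+t(x^*-v^*))$ at $t=0$ is non-positive. This derivative equals $\re\pss{\sum_jw_ju_j}{x^*}-1$. Hence $\|\sum_jw_ju_j\|\le1$.

Fix $k$, and choose a unit functional $x^*$ with $\pss{u_k}{x^*}=1$. Since $\Phi$ is homogeneous of degree $1$, we have for all $\zeta\in\T$
\[
\log\Phi(v^*+\alpha_k\zeta x^*)\le\log\Phi(v^*)+\log(1+\alpha_k)\le\log\Phi(v^*)+\alpha_k.
\]
Integrate in $\zeta$, using the formula $\int_\T\log|a+b\zeta|\,dm(\zeta)=\log\max(|a|,|b|)$. On the left, the term of index $j\neq k$ contributes at least $\alpha_j\log|\pss{u_j}{v^*}|$, and the term of index $k$ at least $\alpha_k\log\alpha_k$. We obtain $\alpha_k\log|w_k|\le\alpha_k$, that is, $|w_k|\le e$.
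\end{proof}

The second lemma is the heart of the paper. Its proof rests on an alternative. If one of the cross terms can reduce the error by itself, we use it. If neither can, the Hahn--Banach Theorem gives two functions which almost annihilate $x^*$ and $x$ respectively, and which have modulus close to $1$ where the error is located. Multiplying by these functions suppresses the cross terms and preserves the size of the quadratic term.

\begin{lemma}\label{step}
Let $\pi$ be as in Proposition \ref{facto}. For all $x\in X$, $x^*\in X^*$ and $h\in Q(\Omega)$ with $\|h\|=1$, there are $u\in X$ and $u^*\in X^*$, both of norm at most $M$, such that
\begin{equation}\label{gain}
\|h-u\otimes x^*-x\otimes u^*-u\otimes u^*\|\le1-\eta.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that \eqref{gain} has no solution with $\|u\|\le M$ and $u^*=0$, and none with $u=0$ and $\|u^*\|\le M$.

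\smallskip
\emph{Step 1: two almost annihilating functions.} The convex set $\{h-u\otimes x^*;\ \|u\|\le M\}$ misses the ball of radius $1-\eta$ of $Q(\Omega)$. So there is $f\in H^\infty(\Omega)$ with $\|f\|_\infty=1$ such that $\re\pss{h-u\otimes x^*}{f}\ge1-\eta$ whenever $\|u\|\le M$. Since $\|h\|=1$, it follows that
\[
\re\pss hf\ge1-\eta\qquad\text{and}\qquad|\pss{u\otimes x^*}{f}|\le\frac\eta M\|u\|\quad\text{for all }u\in X.
\]
For $v\in X$ and $a$ in the unit ball of $A$, we have $\pss{f\cdot(v\otimes x^*)}{a}=\pss{\pi(a)v\otimes x^*}{f}$, which has modulus at most $\eta\|v\|$. Since $A$ is ample,
\begin{equation}\label{killf}
\|f\cdot(v\otimes x^*)\|\le\eta\|v\|\qquad\text{for all }v\in X.
\end{equation}
The same argument, applied to $\{h-x\otimes u^*;\ \|u^*\|\le M\}$, gives $g\in H^\infty(\Omega)$ with $\|g\|_\infty=1$, $\re\pss hg\ge1-\eta$ and
\begin{equation}\label{killg}
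\|g\cdot(x\otimes v^*)\|\le\eta\|v^*\|\qquad\text{for all }v^*\in X^*.
\end{equation}

\smallskip
\emph{Step 2: a part of $h$ with almost constant phase.} Let $(\lambda_j)$ and $(u_j)$ be given by Property (E). Since $(\lambda_j)$ is dominating, there is a finite sum
\[
h_0=\sum_{j\in I}\alpha_j\omega_j\delta_{\lambda_j},\qquad\alpha_j>0,\quad\sum_{j\in I}\alpha_j\le1,\quad\omega_j\in\T,
\]
such that $\|h-h_0\|\le\eta$. Then $\sum_I\alpha_j\re(\omega_jf(\lambda_j))\ge1-2\eta$; in particular, $\sum_I\alpha_j\ge1-2\eta$. Since $|1-z|^2\le2(1-\re z)$ for $|z|\le1$, we get $\sum_I\alpha_j|1-\omega_jf(\lambda_j)|^2\le4\eta$. The same holds for $g$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{phase}
\sum_{j\in I}\alpha_j\,\bigl|1-\omega_j^2\,(fg)(\lambda_j)\bigr|\le4\sqrt\eta.
\end{equation}
Cut $\T$ into seven arcs of equal length, and sort the indices $j$ according to the arc containing $\omega_j^3$. We find $J\subseteq I$ and $\omega\in\T$ such that
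\[
s:=\sum_{j\in J}\alpha_j\ge\frac{1-2\eta}7\ge\frac18\qquad\text{and}\qquad|\omega_j^3-\omega|\le\frac\pi7\le\frac12\quad\text{for }j\in J.
\]
Set $h_1:=\omega\sum_{J}\alpha_j\delta_{\lambda_j}$. For $j\in J$, we have
\[
|\omega_j-\omega\,(fg)(\lambda_j)|\le|1-\omega_j^2\,(fg)(\lambda_j)|+|\omega_j^3-\omega|.
\]
Hence, by \eqref{phase},
\begin{equation}\label{h1}
\|h_0-fg\cdot h_1\|\le(1-s)+4\sqrt\eta+\frac s2\le\frac{15}{16}+4\sqrt\eta.
\end{equation}

\smallskip
\emph{Step 3: the quadratic correction.} Apply Lemma \ref{zenger} to the vectors $u_j$ and the weights $\alpha_j/s$, $j\in J$. This gives $v^*$ and $(w_j)$. Put $v:=\omega s\sum_Jw_ju_j$, so that $\|v\|\le1$ and $\|v^*\|\le1$. For $a\in A$,
\[
\pss{v\otimes v^*-h_1}{a}=\omega s\sum_{j\in J}w_j\pss{\pi(a)u_j-a(\lambda_j)u_j}{v^*}.
\]
Since $|w_j|\le3$, it follows from \eqref{E} that $\|v\otimes v^*-h_1\|\le3\eta$. Combining this with \eqref{killf}, \eqref{killg}, \eqref{h1} and $\|h-h_0\|\le\eta$, we obtain
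\begin{equation}\label{last}
\bigl\|h-f\cdot(v\otimes x^*)-g\cdot(x\otimes v^*)-fg\cdot(v\otimes v^*)\bigr\|\le\frac{15}{16}+4\sqrt\eta+6\eta<0.98.
\end{equation}

Finally, choose $f_n,g_n$ in the unit ball of $A$ converging pointwise to $f,g$. By Fact \ref{approx}, the norm in \eqref{last} remains smaller than $0.98$ when $f,g$ are replaced by $f_n,g_n$ with $n$ large. For such an $n$, the vectors $u:=\pi(f_n)v$ and $u^*:=\pi(g_n)^*v^*$ have norm at most $M$ and satisfy \eqref{gain}.
\end{proof}

The functions $f$ and $g$ need not act on $X$: the passage to $f_n$ and $g_n$ takes place in $Q(\Omega)$. Moreover, the bounds in Lemma \ref{step} do not depend on $x$ and $x^*$. The lemma can therefore be iterated, and both resulting sequences converge in norm. This is why the reflexivity of $X$ plays no role.

\begin{proof}[Proof of Proposition \ref{facto}]
Start with $(x_0,x_0^*):=(x,x^*)$. Given $(x_n,x_n^*)$, let $\varepsilon_n:=\|h-x_n\otimes x_n^*\|$, and stop if $\varepsilon_n=0$. Otherwise, apply Lemma \ref{step} to
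\[
\varepsilon_n^{-1/2}x_n,\qquad\varepsilon_n^{-1/2}x_n^*,\qquad\varepsilon_n^{-1}(h-x_n\otimes x_n^*),
\]
and set $x_{n+1}:=x_n+\varepsilon_n^{1/2}u$ and $x_{n+1}^*:=x_n^*+\varepsilon_n^{1/2}u^*$. Then $\varepsilon_{n+1}\le(1-\eta)\varepsilon_n$. So, for each of the two sequences, the norms of the increments have sum at most
\[
M\varepsilon_0^{1/2}\sum_{n\ge0}(1-\eta)^{n/2}\le\frac{2M}\eta\,\varepsilon_0^{1/2}.
\]
The limits (or last terms) $y$ and $y^*$ have the required properties.
\end{proof}

\subsection{Reflexivity}
The idea of deducing reflexivity from a dense set of vectors on which the operator can be computed is familiar from the Hilbertian theory \cite{BC}. The estimate in Proposition \ref{facto} makes it easy to carry out.

\begin{proposition}\label{refl}
Let $T\in\bx$ be polynomially bounded and absolutely continuous, with Property \emph{(E)} and with no non-trivial hyperinvariant subspace. If $S\in\bx$ preserves all the invariant subspaces of $T$, then there is $\phi\in H^\infty(\D)$ such that
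\[
\pss{Sx}{x^*}=\pss{x\otimes x^*}{\phi}\qquad\text{for all }x\in X,\ x^*\in X^*.
\]
In particular, $T$ is reflexive.
\end{proposition}

\begin{proof}
For each $x$, the vector $Sx$ lies in the invariant subspace $Z_x$ generated by $x$. Hence
\begin{equation}\label{zero}
x\otimes x^*=0\ \Longrightarrow\ \pss{Sx}{x^*}=0.
\end{equation}
We first show that
\begin{equation}\label{linear}
ST=TS\qquad\text{and}\qquad|\pss{Sx}{x^*}|\le\|S\|\,\|x\otimes x^*\|\quad\text{for all }x,x^*.
\end{equation}

Suppose that $x\otimes x^*=c\,\delta_\lambda$. Then $(T-\lambda)x\otimes x^*=0=x\otimes(T^*-\lambda)x^*$. By \eqref{zero}, both $\pss{STx}{x^*}$ and $\pss{TSx}{x^*}$ are equal to $\lambda\pss{Sx}{x^*}$. Moreover, $|\pss{Sx}{x^*}|\le|c|\,\|S\|$. For $c=0$, this is \eqref{zero}. For $c\neq0$, the subspace $Z_x\cap\ker x^*$ is $T$-invariant and has codimension $1$ in $Z_x$. So $S$ acts on the quotient as a scalar $\gamma$ with $|\gamma|\le\|S\|$, and $\pss{Sx}{x^*}=\gamma\pss{x}{x^*}=\gamma c$.

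Suppose next that $x\otimes x^*=\sum_{j=1}^nc_j\delta_{\lambda_j}$, with distinct points $\lambda_j$. Let $\ell_j$ be the associated Lagrange polynomials. Then $x=\sum_j\ell_j(T)x$ and $\ell_j(T)x\otimes x^*=c_j\delta_{\lambda_j}$. By the previous case,
\[
\pss{(ST-TS)x}{x^*}=0\qquad\text{and}\qquad|\pss{Sx}{x^*}|\le\|S\|\sum_j|c_j|.
\]

In general, $x\otimes x^*$ is the limit of a sequence $(h_k)$ of such finite sums, each satisfying $\sum_j|c_j|\le\|x\otimes x^*\|$. By Proposition \ref{facto}, we can write $h_k=y_k\otimes y_k^*$ with $y_k\to x$ and $y_k^*\to x^*$ in norm. This proves \eqref{linear}.

\smallskip
By \eqref{linear} and the Hahn--Banach Theorem, for each $x\in X$ there is $\phi_x\in H^\infty(\D)$ such that $\pss{Sx}{x^*}=\pss{x\otimes x^*}{\phi_x}$ for all $x^*$. Replacing $x^*$ by $f(T)^*x^*$ with $f\in A(\D)$, we get
\begin{equation}\label{local}
x\otimes S^*x^*=Sx\otimes x^*=\phi_x\cdot(x\otimes x^*)\qquad\text{for all }x^*.
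\end{equation}
It remains to see that $\phi_x$ does not depend on $x\ne0$. For $\psi\in H^\infty(\D)\setminus\{0\}$, consider
\[
N_\psi:=\{x\in X;\ \psi\cdot(x\otimes x^*)=0\text{ for all }x^*\in X^*\}.
\]
This subspace is hyperinvariant, because $Rx\otimes x^*=x\otimes R^*x^*$ whenever $RT=TR$. It is not $X$, since we can solve $x\otimes x^*=\delta_\lambda$ at a point $\lambda$ where $\psi(\lambda)\neq0$. So $N_\psi=\{0\}$.

Let $x_1,x_2\ne0$. Write $\phi_i:=\phi_{x_i}$, $a:=\phi_1-\phi_{x_1+x_2}$ and $b:=\phi_{x_1+x_2}-\phi_2$. By \eqref{local},
\[
a\cdot(x_1\otimes x^*)=b\cdot(x_2\otimes x^*)\qquad\text{for all }x^*.
\]
Replacing $x^*$ by $S^*x^*$ gives
\[
a\phi_1\cdot(x_1\otimes x^*)=b\phi_2\cdot(x_2\otimes x^*)=a\phi_2\cdot(x_1\otimes x^*).
\]
Since $x_1\neq0$, it follows that $a(\phi_1-\phi_2)=0$. If $a\ne0$, then $\phi_1=\phi_2$. If $a=0$, then $b=0$ because $x_2\neq0$, and again $\phi_1=\phi_2$.

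Let $\phi$ be the common value, and let $p_n$ be its Fej\'er means. By Fact \ref{approx}, $p_n(T)\to S$ in the Weak Operator Topology.
\end{proof}

\section{Dominating spectra and $M$-spectral sets}\label{S5}

We now leave the disk. Say that an ample algebra $A\subseteq H^\infty(\Omega)$ has the \emph{division property} if it contains the coordinate functions and if, for each $\lambda\in\Omega$, there is a constant $C_\lambda$ such that every $f\in A$ can be written as
\[
f=f(\lambda)+\sum_{i=1}^d(z_i-\lambda_i)f_i,\qquad f_i\in A,\quad\|f_i\|_\infty\le C_\lambda\|f\|_\infty.
\]
This is elementary for $A=H^\infty(\Omega)$ when $\Omega$ is a planar open set or a polydisk, and it also holds when $\Omega$ is a ball \cite[Section 6.6]{Ru}. Given a representation $\pi$ of $A$, let $\sigma_{ap}(\pi)$ be the set of all $\lambda\in\Omega$ such that $\inf_{\|u\|=1}\sum_i\|\pi(z_i)u-\lambda_iu\|=0$.

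\begin{proposition}\label{dom}
Let $A\subseteq H^\infty(\Omega)$ be ample with the division property, and let $\pi:A\to\bx$ be an absolutely continuous representation. If $\sigma_{ap}(\pi)$ is dominating, then $\pi(A)$ has a non-trivial invariant subspace. When $d=1$, it is enough that $\sigma(\pi(z))\cap\Omega$ be dominating.
\end{proposition}

\begin{proof}
Let $(\lambda_j)_{j\ge1}$ be a dense sequence in $\sigma_{ap}(\pi)$. By the division property, there are unit vectors $u_j$ such that $\|\pi(f)u_j-f(\lambda_j)u_j\|\le2^{-j}\eta\|f\|_\infty$ for all $f\in A$. So $\pi$ has Property (E), and we apply Proposition \ref{facto} and Fact \ref{inv}. If $d=1$ and some $\lambda\in\sigma(\pi(z))\cap\Omega$ is not in $\sigma_{ap}(\pi)$, then the range of $\pi(z)-\lambda$ is already a non-trivial invariant subspace for $\pi(A)$.
\end{proof}

A compact set $K\supseteq\sigma(T)$ is an \emph{$M$-spectral set} for $T$ if $\|f(T)\|\le M\sup_K|f|$ for all rational functions $f$ with poles off $K$. The functional calculus then extends to the uniform closure $R(K)$ of these functions. For Hilbert spaces, the next result is Stampfli's theorem \cite{St}.

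\begin{corollary}\label{stampfli}
Let $X$ be any complex Banach space of dimension at least $2$. If $\sigma(T)$ is an $M$-spectral set for $T\in\bx$, then $T$ has a non-trivial invariant subspace.
\end{corollary}

\begin{proof}
We follow Stampfli's reduction to a Dirichlet algebra. By \cite{St}, there is a compact set $K\supseteq\sigma(T)$, with interior $\Omega$, such that $R(K)$ is a Dirichlet algebra on $\partial K$ and $\sigma(T)\cap\Omega$ is dominating in $\Omega$ (if $\Omega\neq\emptyset$). Let $\nu$ be a finite measure obtained by summing, with positive weights, one harmonic measure for each component of $\Omega$; thus $\nu=0$ if $\Omega=\emptyset$. We use the following standard properties of a Dirichlet algebra $R(K)$; see \cite{GG} and \cite[Chapters V and VI]{Co}.
\begin{enumerate}[\rm (a)]
\item Every measure on $\partial K$ annihilating $R(K)$ is absolutely continuous with respect to $\nu$. Consequently, for each compact $F\subseteq\partial K$ with $\nu(F)=0$, some $p\in R(K)$ satisfies $p=1$ on $F$ and $|p|<1$ on $K\setminus F$.
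\item The algebra $A:=R(K)_{|\Omega}$ is ample in $H^\infty(\Omega)$.
\item Every measure $\mu\ll\nu$ agrees on $R(K)$ with an element of $Q(\Omega)$.
\end{enumerate}

If $\sigma(T)$ is a single point, then $T$ is a scalar. So we may assume that $\sigma(T)$ has at least two points, and that $T$ has no non-trivial hyperinvariant subspace. Then $\Omega\ne\emptyset$. Indeed, otherwise $R(K)=C(K)$ by (a), and we can choose $f,g\in C(K)$ with $fg=0$, neither of which vanishes identically on $\sigma(T)$. The subspace $\ker f(T)$ would be non-trivial and hyperinvariant.

Given $x$ and $x^*$, represent $f\mapsto\pss{f(T)x}{x^*}$ on $R(K)$ by a measure $\mu$ on $\partial K$ with $\|\mu\|\le M\|x\|\,\|x^*\|$. Let $F$ and $p$ be as in (a). Since $\sigma(T)$ meets $\Omega$, we have $p(T)\ne I$, so $I-p(T)$ has dense range. By Fact \ref{peak}, $\mu(F)=0$. Hence $\mu\ll\nu$.

As $\nu$ is carried by $\overline\Omega$, it follows that $\|f(T)\|\le M\sup_\Omega|f|$ for all $f\in R(K)$. So $f\mapsto f(T)$ defines a representation of $A$, which is absolutely continuous by (c). The algebra $A$ has the division property, because $(f-f(\lambda))/(z-\lambda)\in R(K)$ for $f\in R(K)$ and $\lambda\in\Omega$. Proposition \ref{dom} now applies.
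\end{proof}

\section{Concluding comments and questions}\label{S6}

Polynomial boundedness is used in an essential way in Lemma \ref{step}, where we apply functions about which only the supremum norm is known. Contractions on $\ell_p$, $p\ne2$, need not be polynomially bounded, as the shift shows. So Theorem \ref{main} does not decide the question of \cite{GM,GMM} about typical contractions on these spaces, nor the following stronger one.

\begin{question}
Let $1<p<\infty$, $p\ne2$. Does every contraction on $\ell_p$ whose spectrum contains $\T$ have a non-trivial invariant subspace?
\end{question}

Corollaries \ref{jordan} and \ref{stampfli} suggest a common generalization.

\begin{question}
Let $T\in\bx$ satisfy $\|f(T)\|\le M\sup_{\sigma(T)}|f|$ for all \emph{polynomials} $f$. Must $T$ have a non-trivial invariant subspace?
\end{question}

What is missing here is an analogue of Lemma \ref{apostol}. Its proof uses contours crossing the boundary of the polynomial hull of $\sigma(T)$, and suitable contours need not exist when that boundary is irregular.

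\medskip
Finally, the assumption on hyperinvariant subspaces in Proposition \ref{refl} served only to show that $\phi_x$ is independent of $x$.

\begin{question}
Is every absolutely continuous polynomially bounded operator with Property (E) reflexive?
\end{question}

\end{document}
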